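\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\wdim}{\operatorname{wdim}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\rank}{\operatorname{rank}}

\title{Factorization costs exactly one layer of products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi and Saraf proved that, in characteristic zero, taking a factor increases circuit size polynomially and depth by an unspecified constant. We determine the optimal increase in product-depth. If a polynomial of degree $d$ has a circuit of size $s$ and product-depth $\Gamma$, then every factor has a circuit of size $s\cdot d^{O(1)}$ and product-depth $\Gamma+1$ over the same field. For every $\Gamma\ge1$, staying at product-depth $\Gamma$ can require size $s^{\Omega(\log s)}$. In total depth, the optimal increase is exactly $2$ at every odd depth $\Delta\ge3$, and is $2$ or $3$ at every even depth.

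The upper bound comes from an identity: over the algebraic closure, a factor of $f$ is a truncated product of translates of $f$. The lower bound comes from a theorem that lifts the number of monomials of any polynomial to circuit size at any fixed product-depth.
\end{abstract}

\section{Introduction}

How much deeper than a polynomial can its factors be? Kaltofen \cite{Kal89} showed that, in characteristic zero, factors of low-degree polynomials with small circuits have small circuits. For a long time, control of the depth was available only under further hypotheses. Dvir, Shpilka \& Yehudayoff \cite{DSY09} added three layers to compute roots of polynomials of bounded individual degree, and Oliveira \cite{Oli16} added five to compute all factors of such polynomials. Chou, Kumar \& Solomon \cite{CKS19} treated factors of low degree.

Bhattacharjee, Kumar, Rai, Ramanathan, Saptharishi \& Saraf \cite[Theorem 1.1]{BKR25a} removed these hypotheses. They proved that if an $n$-variate polynomial of degree $d$ has a circuit of size $s$ and depth $\Delta$, then its factors have circuits of size $\poly(s,d,n)$ and depth $\Delta+O(1)$. They also proved closure for formulas. Their later papers treat large finite fields \cite{BKR25b} and reduce factorization to whitebox identity testing \cite{BKR26}, again with an unspecified constant increase in depth.

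Less is known about how large an increase is necessary. Von zur Gathen \& Kaltofen \cite{GK85} observed that
\begin{equation}\label{eq:gk}
\prod_{i=1}^k (z_i^d-1)=\prod_{i=1}^k(z_i-1)\cdot\prod_{i=1}^k(1+z_i+\dots+z_i^{d-1})
\end{equation}
has $2^k$ monomials and a factor with $d^k$ monomials. Armand et al.\ \cite{ADH25} lifted this example to read-once oblivious branching programs. Over $\mathbb C$, however, the factor in \eqref{eq:gk} is a product of linear forms. We know of no earlier result that rules out closure in characteristic zero at the same product-depth, even for $\Sigma\Pi\Sigma$ circuits.

\subsection{Our results}

The \emph{product-depth} of a circuit is the largest number of product gates on a path. We show that one more layer of products always suffices and is sometimes needed.

\begin{theorem}[One layer suffices]\label{thm:upper}
Let $\F$ be any field of characteristic zero, let $f\in\F[\x]$ have degree $d\ge1$, and let $g\in\F[\x]$ divide $f$.
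\begin{enumerate}
\item If $f$ has a circuit of size $s$ and product-depth $\Gamma$, then $g$ has a circuit over $\F$ of size $s\cdot\poly(d)$ and product-depth $\Gamma+1$. The same holds for formulas.
\item If $f$ has a circuit of size $s$ and constant depth $\Delta$, then $g$ has a circuit over $\F$ of size $\poly(s)$ and depth $\Delta+2$ when $\Delta$ is odd, or $\Delta+3$ when $\Delta$ is even.
\end{enumerate}
\end{theorem}

\begin{theorem}[One layer is needed]\label{thm:lower}
Let $\F$ be any field of characteristic zero.
\begin{enumerate}
\item For every $\Gamma\ge1$ there is an explicit family $\{f_d\}$ with formulas of size $\poly(d)$ and product-depth $\Gamma$, such that an irreducible factor of $f_d$ requires circuits of size $d^{\Omega(\log d)}$ at product-depth $\Gamma$.
\item For every $\Delta\ge2$ there is an explicit family $\{f_d\}$ with formulas of size $\poly(d)$ and depth $\Delta$, such that an irreducible factor of $f_d$ requires circuits of size $d^{\Omega(\log d)}$ at depth $\Delta+1$.
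\end{enumerate}
\end{theorem}

\begin{remark}
The two theorems match at every product-depth $\Gamma\ge1$ and at every odd depth $\Delta\ge3$. At even depths they leave a gap of one layer, which our construction uses only to replace each input $x_i$ by $tx_i+v_i$.

Appendix~\ref{app} extends Theorem~\ref{thm:upper} to algebraically closed and large finite fields of characteristic $p$, with the same restriction on multiplicities as in \cite{BKR25a,BKR25b}. We prove the lower bound only in characteristic zero.
\end{remark}

Theorem~\ref{thm:lower} follows from a general lifting theorem. Let $A=A_{\Gamma,N}$ be the read-once formula with $2\Gamma-1$ alternating layers of gates of fan-in $N$, with products at the top and at the bottom. For $G\in\F[z_1,\dots,z_k]$, let $\|G\|$ be its number of monomials. Write $G\circ A=G(A_1,\dots,A_k)$, where the $A_i$ are copies of $A$ on disjoint variables.

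\begin{theorem}[Lifting sparsity]\label{thm:lift}
Let $\F$ have characteristic zero and fix $\Gamma\ge1$. For all $k,d\ge2$ there is $N=\poly(k,d)$ such that, for every $G\in\F[z_1,\dots,z_k]$ of individual degree less than $d$, every circuit of product-depth $\Gamma$ for $G\circ A_{\Gamma,N}$ has size at least $\|G\|/150$.
\end{theorem}

Expanding $G$ into monomials gives a formula of product-depth $\Gamma$ and size $\|G\|\cdot\poly(k,d)$, so this is tight up to a factor $\poly(k,d)$. Every gap between the sparsity of a polynomial and that of a factor therefore reappears at every product-depth. This includes the recent examples of \cite{Gap26}, in which the exponent of the gap grows polynomially with the individual degree. We will only need \eqref{eq:gk}.

\subsection{Proof overview}

\subsubsection*{Factors as products of translates}
The proof in \cite{BKR25a} extracts the squarefree part, computes its power series roots, and multiplies some of them together. Each stage costs depth. We replace all three stages by one resultant.

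Suppose $f=gh$ with $g,h$ coprime, and let $y$ parametrize a generic line. Choose a univariate $W(y)$ that agrees to high order with $y$ at the roots of $g$ on this line, and with $1$ at the roots of $h$. Now translate the line by $\x$. Computed over the roots of $f$, the resultant of $f$ and $W$ agrees to high order with a shift of $g$, up to a scalar. Computed over the roots of $W$, it is a product of translates of $f$.

\subsubsection*{The lower bound}
We substitute into the gadgets so that $A_i$ becomes $\exp(\lambda_iQ)$, where $Q$ is a fixed polynomial in square-zero variables. These variables carry positive and negative \emph{charges}, chosen so that no low-degree monomial has charge zero, while $Q$ does. With a suitable weighting of dimensions, elements of large charge act with very small rank, so we can set many of them to zero and keep a large power of $Q$ alive. This makes every gate below the top products a low-degree polynomial. A circuit of size $s$ then yields an expression for $G(e^{\lambda_1Q},\dots,e^{\lambda_kQ})$ using $O(s)$ exponentials of low-degree polynomials. Shifted partial derivatives in $\lambda$ show that $\Omega(\|G\|)$ exponentials are needed.

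\subsubsection*{Connections to earlier techniques}
Computing symmetric functions of roots without computing the roots is the theme of Andrews \& Wigderson \cite{AW24}. Logarithms and logarithmic derivatives are standard tools for separating factors; see \cite{DSS22,BKR26}. The plan of lifting \eqref{eq:gk} by a gadget is from \cite{ADH25}. Our charges adapt the lopsided weights of Limaye, Srinivasan \& Tavenas \cite{LST21}, refined in \cite{BDS22}. We understand that ranks of operators built from two oppositely acting groups of variables are also used in \cite{Ope26}, for homogeneous depth-five circuits. Shifted partial derivatives are due to Kayal \cite{Kay12}. Converting sums of powers into products by exponentiation goes back to \cite{Sax08,GKKS16}.

\subsection*{Organization}
Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:formula} proves the product identity, and Section~\ref{sec:closure} deduces Theorem~\ref{thm:upper}. Section~\ref{sec:lift} proves Theorem~\ref{thm:lift}, and Section~\ref{sec:apps} deduces Theorem~\ref{thm:lower}. The upper and lower bounds can be read independently.

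\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation:}
\begin{itemize}\itemsep0pt
\item Outside the appendix, $\F$ has characteristic zero.
\item Circuits have sum and product gates of unbounded fan-in, variables or constants at the leaves, and constants on the wires. The size is the number of wires, taken to be at least $1$. The depth is the length of the longest path.
\item A circuit of size $s$ and constant depth can be unfolded into a formula of size $\poly(s)$. Merging adjacent gates of the same type makes the formula \emph{alternating} without increasing its depth.
\item For nilpotent $u$, we define $\exp(u)$, $\log(1+u)$ and $(1+u)^\gamma$ by their power series.
\item For a polynomial or truncated power series $u(\x)$ with $u(\mathbf 0)\ne0$, put $[u]=u/u(\mathbf 0)$.
\end{itemize}

\subsection{Interpolation}
Every coefficient of a polynomial of degree at most $B$ in $t$ is a fixed linear combination of its values at any $B+1$ distinct field elements. In particular, if $\deg U\le B$, then each truncation of $U(\x)$ by degree is a linear combination of $B+1$ polynomials $U(t\x)$ with $t\in\F$.

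\subsection{Restricting to a line}
Write $f=c\prod_i f_i^{e_i}$, where the $f_i$ are irreducible over $\F$ and pairwise non-associate. Call $(\va,\vb)\in\F^n\times\F^n$ \emph{good} for $f$ if the polynomials $\pi_i(y)=f_i(\vb+y\va)$ are pairwise coprime, $\deg\pi_i=\deg f_i$, and $\pi_i(0)\neq0$.

\begin{lemma}\label{lem:good}
Over any field with more than $d^2+d$ elements, every $f$ of degree $d$ has a good pair.
\end{lemma}
\begin{proof}
Choose $\va$ at which the top homogeneous part of $f$ is nonzero. Then $f_i(\x+y\va)$ has degree $\deg f_i$ in $y$, with a constant leading coefficient. These polynomials are irreducible and pairwise non-associate, since $\x\mapsto\x+y\va$ is an automorphism of $\F[\x,y]$. By Gauss' lemma their pairwise resultants in $y$ are nonzero. The product of $f$ and these resultants has degree at most $d^2+d$. Choose $\vb$ at which it is nonzero.
\end{proof}

\subsection{Two classical facts}

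\begin{theorem}[Strong Lefschetz property \cite{Sta80}]\label{thm:lef}
In characteristic zero, consider the ring $\F[z_1,\dots,z_n]/\langle z_1^{l_1},\dots,z_n^{l_n}\rangle$, and let $\sigma=\sum_i(l_i-1)$. For $\sigma/2\le j\le\sigma$, multiplication by $(z_1+\dots+z_n)^{2j-\sigma}$ is a bijection from the part of degree $\sigma-j$ to the part of degree $j$.
\end{theorem}

\begin{theorem}[Littlewood--Offord--Erd\H{o}s \cite{Erd45}]\label{thm:lo}
A sum of $r$ nonzero real numbers with independent uniform signs takes any given value with probability at most $\binom{r}{\lfloor r/2\rfloor}2^{-r}\le r^{-1/2}$.
\end{theorem}

\section{Explicit formulas for factors}\label{sec:formula}

\begin{theorem}[Product identity]\label{thm:product}
Let $f$ have degree $d$, let $g$ divide $f$, and let $(\va,\vb)$ be good for $f$. There are $\beta_1,\dots,\beta_r\in\overline\F$, with $r\le d(d+1)$ and $f(\vb+\beta_j\va)\neq0$, such that
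\begin{equation}\label{eq:product}
[g(\vb+\x)]\equiv\prod_{j=1}^r[f(\vb+\beta_j\va+\x)]\pmod{\langle\x\rangle^{d+1}}.
\end{equation}
\end{theorem}
\begin{proof}
Let $\K=\overline\F$ and $S=\K[\x]/\langle\x\rangle^{d+1}$. Up to a scalar, $g=\prod_if_i^{k_i}$. Put $P_i(y)=f_i(\vb+y\va+\x)\in S[y]$. Its leading coefficient is a nonzero scalar, so $S[y]/\langle P_i\rangle$ is a free $S$-module. The coefficients of $\pi_i-P_i$ lie in $\langle\x\rangle$, and hence
\[
\pi_i^{d+1}=(\pi_i-P_i)^{d+1}=0\quad\text{in }S[y]/\langle P_i\rangle .
\]
We therefore have a group homomorphism
\[
\nu_i:\bigl(\K[y]/\langle\pi_i^{d+1}\rangle\bigr)^*\to1+\langle\x\rangle\subset S,\qquad
\nu_i(W)=\bigl[\det(\text{multiplication by $W$ on }S[y]/\langle P_i\rangle)\bigr].
\]
It sends nonzero scalars to $1$. The characteristic polynomial of multiplication by $y$ is a scalar multiple of $P_i$. Thus $\nu_i(y-\beta)=[P_i(\beta)]$ whenever $\pi_i(\beta)\ne0$.

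\emph{Step 1.} We find units $W_i$ with $\nu_i(W_i)^{e_i}=\nu_i(y)^{k_i}$. The ring $\K[y]/\langle\pi_i^{d+1}\rangle$ is a product of rings $\K[y]/\langle(y-\alpha)^l\rangle$ with $\alpha\ne0$. By the binomial series, $y$ has an $e_i$-th root in it. Let $W_i$ be the $k_i$-th power of this root.

\emph{Step 2.} By the Chinese remainder theorem there is $W\in\K[y]$ of degree less than $d(d+1)$ with $W\equiv W_i\pmod{\pi_i^{d+1}}$ for all $i$. Write $W$ as a scalar times $\prod_{j=1}^r(y-\beta_j)$. No $\beta_j$ is a root of any $\pi_i$, since the $W_i$ are units.

In $S$ we now have
\[
\prod_j[f(\vb+\beta_j\va+\x)]=\prod_i\prod_j\nu_i(y-\beta_j)^{e_i}=\prod_i\nu_i(W_i)^{e_i}=\prod_i\nu_i(y)^{k_i}=[g(\vb+\x)].\qedhere
\]
\end{proof}

The translates can be taken over the base field if we allow exponents from $\F$.

\begin{corollary}\label{cor:base}
There are $\vv_0,\dots,\vv_{d^2}\in\F^n$ with $f(\vv_j)\ne0$, and $\gamma_0,\dots,\gamma_{d^2}\in\F$, such that
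\[
[g(\vb+\x)]\equiv\prod_{j}[f(\vv_j+\x)]^{\gamma_j}\pmod{\langle\x\rangle^{d+1}}.
\]
\end{corollary}
\begin{proof}
Let $\pi(y)=f(\vb+y\va)$ and $L(y)=\log\bigl(f(\vb+y\va+\x)/\pi(y)\bigr)\bmod\langle\x\rangle^{d+1}$. Expanding the logarithm shows that $\pi(y)^dL(y)$ is a polynomial of degree at most $d^2$ in $y$. Choose distinct $y_0,\dots,y_{d^2}\in\F$ that are not roots of $\pi$. By interpolation, each $L(\beta_j)$ is an $\overline\F$-linear combination of $L(y_0),\dots,L(y_{d^2})$. Taking logarithms in \eqref{eq:product} gives
\[
\log[g(\vb+\x)]\equiv\sum_j\gamma_jL(y_j)
\]
with $\gamma_j\in\overline\F$. The left side and all the $L(y_j)$ have coefficients in $\F$. Applying an $\F$-linear projection $\overline\F\to\F$ that fixes $1$, we may take $\gamma_j\in\F$. Put $\vv_j=\vb+y_j\va$ and exponentiate.
\end{proof}

\section{Closure with one extra layer of products}\label{sec:closure}

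We first remove the exponents $\gamma_j$ without leaving $\F$.

\begin{lemma}\label{lem:powers}
Let $u_1,\dots,u_m\in\langle\x\rangle$ and $\gamma_1,\dots,\gamma_m\in\F$. Modulo $\langle\x\rangle^{d+1}$, the series $\prod_j(1+u_j)^{\gamma_j}$ is an $\F$-linear combination of at most $(d+1)^3$ products, each having at most $2md^2$ factors of the form $1+cu_j$ with $c\in\F$.
\end{lemma}
\begin{proof}
The series $z/(1+iz)$ for $0\le i<d$ span $z\F[z]$ modulo $z^{d+1}$, because their coefficients form a Vandermonde matrix. Choose $c_{ij}\in\F$ with $\gamma_j\log(1+z)\equiv\sum_ic_{ij}z/(1+iz)$. Working modulo $\langle\x\rangle^{d+1}$, define
\[
P_\epsilon=\prod_{i,j}\bigl(1+(i+\epsilon c_{ij})u_j\bigr),\qquad L(\epsilon)=\frac{\log P_\epsilon-\log P_0}{\epsilon}.
\]
Then $L(\epsilon)$ is a polynomial in $\epsilon$, and
\[
L(0)=\sum_{i,j}\frac{c_{ij}u_j}{1+iu_j}=\sum_j\gamma_j\log(1+u_j).
\]
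In the expansion of $L(\epsilon)$, the coefficient of $u_j^l$ has degree less than $l$ in $\epsilon$. Hence $\exp L(\epsilon)$ has degree at most $d$ in $\epsilon$. The desired series $\exp L(0)$ is therefore a linear combination of the values
\[
\exp L(\epsilon)=P_\epsilon^{1/\epsilon}P_0^{-1/\epsilon},\qquad\epsilon=1,\dots,d+1.
\]
By the binomial series, each value is a linear combination of the products $P_\epsilon^aP_0^b$ with $0\le a,b\le d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Apply Lemma~\ref{lem:powers} to Corollary~\ref{cor:base}, with $u_j=[f(\vv_j+\x)]-1$. This gives a polynomial of degree $\poly(d)$ whose truncation at degree $d$ is $[g(\vb+\x)]$. Truncate by interpolation, multiply by $g(\vb)$, and replace $\x$ by $\x-\vb$. The result is an identity over $\F$ of the form
\begin{equation}\label{eq:final}
g(\x)=\sum_{i\le\poly(d)}c_i\prod_{j\le\poly(d)}\bigl(\alpha_{ij}+\alpha'_{ij}\,f(t_i\x+\vv_{ij})\bigr).
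\end{equation}
Each factor has size $O(s)$ and product-depth $\Gamma$, and is a formula if $f$ is. This proves the first part.

For the second part, take an alternating formula for $f$ and note that $d\le s^\Delta$. A substitution $x_l\mapsto tx_l+v_l$ is absorbed if the leaf feeds a sum gate. Otherwise it needs one new sum gate.

Suppose the root is a sum. The root absorbs $\alpha_{ij}$ and $\alpha'_{ij}$, so each factor in \eqref{eq:final} has depth at most $\Delta+1$. If $\Delta$ is odd, every product gate is at distance at most $\Delta-2$ from the root, and each factor has depth at most $\Delta$. The outer sum and product add two layers.

Suppose the root is a product, so that $f$ is a scalar times a product of at most $d$ nonconstant polynomials $h_l$. Each $h_l$ is a leaf, or has depth at most $\Delta-1$ and a sum at its root. Since $[f(\vv_j+\x)]^{\gamma_j}=\prod_l[h_l(\vv_j+\x)]^{\gamma_j}$, Lemma~\ref{lem:powers} also gives \eqref{eq:final} with each occurrence of $f$ replaced by some $h_l$. The factors then have depth at most $\Delta$, and $g$ has depth at most $\Delta+2$.
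\end{proof}

\section{Lifting sparsity to circuit size}\label{sec:lift}

In this section we may assume that $\F$ is algebraically closed. Implied constants depend only on $\Gamma$.

\subsection{Charges}

Let $H=2\Gamma-1$ and $T=C(kd)^2$, where $C$ is a sufficiently large integer depending on $\Gamma$. Put $D_0=2T$ and $q_0=1$. For $0\le h<H$ put
\[
a_h=4D_h,\qquad q_{h+1}=a_hq_h,\qquad D_{h+1}=2Tq_{h+1}D_h .
\]
Finally put
\[
\tau=2Tq_HD_H,\qquad\ell=k^2d\tau,\qquad a_H=kd(\ell+1).
\]
All of these numbers are $T^{O(1)}$. For $0\le h\le H$ let $\chi_h=q_h\sum_{h<j\le H}1/q_j$. Then $\chi_H=0$, and for $h<H$,
\[
\chi_{h+1}=a_h\chi_h-1,\qquad 1/a_h\le\chi_h\le2/a_h.
\]

We use variables of two types. Those of type $x$ have \emph{charge} $\chi_0$, and those of type $y$ have charge $-1$. The charge of a monomial is the sum of the charges of its variables, and is a multiple of $1/q_H$. For the rest of this section, \emph{homogeneous} and \emph{graded} refer to charge.

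\begin{lemma}\label{lem:gap}
For $h<H$, the charge of a monomial of degree between $1$ and $D_h$ has absolute value at least $1/q_{h+1}$.
\end{lemma}
\begin{proof}
Suppose the monomial has $i$ variables of type $x$. The case $i=0$ is clear. Otherwise, $q_h$ times the charge is an integer plus $i\chi_h$, and $1/a_h\le i\chi_h\le1/2$. So the charge has absolute value at least $1/(a_hq_h)$.
\end{proof}

Define polynomials $v_h,u_h$ for $0\le h\le H$ as follows.
\begin{itemize}\itemsep0pt
\item $v_0$ is a variable of type $x$.
\item $u_h$ is the sum of $1536\,a_h^2$ copies of $v_h$ on disjoint variables.
\item $v_{h+1}=y\cdot u_h^{a_h}$, where $y$ is a new variable of type $y$.
\end{itemize}
Both $v_h$ and $u_h$ are homogeneous of charge $\chi_h\geq0$. In particular $Q:=u_H$ has charge $0$. Let $\w=(w_1,\dots,w_B)$ be the variables of $Q$, so $B=T^{O(1)}$, and let
\[
R=\F[\w]/\langle w_1^2,\dots,w_B^2\rangle.
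\]
Let $\lambda=(\lambda_1,\dots,\lambda_k)$ be new variables of charge $0$, and let $\m$ be the ideal of $R[\lambda]$ generated by $\w$. The degree of an element of $R[\lambda]$ is its total degree in $\w$ and $\lambda$.

\begin{lemma}[Substitution into the gadgets]\label{lem:gadget}
For some $N=T^{O(1)}$, there is a substitution for the variables of $A_1,\dots,A_k$ under which $A_i=\exp(\lambda_iQ)$ in $R[\lambda]$. Each variable receives a sum of at most $B+1$ terms, each a scalar multiple of $1$, of some $w_j$, or of some $\lambda_iw_j$.
\end{lemma}
\begin{proof}
Say that an element of $R$ has \emph{level} $j$ if it is the value of a formula in $\w$ of size $T^{O(1)}$ and product-depth at most $j$. The linear form $u_0$ has level $0$. Suppose $u=u_h$ has level $j$, where $h=2j<H$, and put $a=a_h$. Since $y^2=0$,
\[
yu^a=\frac{(u+y)^{a+1}-u^{a+1}}{a+1}.
\]
For $z\in\F$, it follows that $\exp(zu_{h+1})$ is a product of $T^{O(1)}$ elements $\exp(ct^{a+1})$, where $c\in\F$ and $t$ is a copy of $u$ or of $u+y$. As $t^{B+1}=0$, each of these is a polynomial of degree at most $B$ in $t$, which splits into linear factors over $\F$. Thus $\exp(zu_{h+1})$ is a product of $T^{O(1)}$ elements of level $j$.

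If $h+1<H$, interpolation in $z$ writes $u_{h+1}^{a_{h+1}}$ as a linear combination of $B+1$ such products. Adding a factor $y$ to each product and summing over copies shows that $u_{h+2}$ has level $j+1$. By induction, $\exp(Q)$ is a product of $T^{O(1)}$ elements of level $\Gamma-1$.

Make this formula alternating and layered, pad its sums with zeros and its products with ones, and push the scalars down. It becomes $A_{\Gamma,N}$ evaluated at affine forms in $\w$. For the $i$-th gadget, multiply by $\lambda_i$ the new variable $y$ in each copy of $v_H$. This is a homomorphism $R\to R[\lambda]$ that sends $Q$ to $\lambda_iQ$.
\end{proof}

\subsection{A weighted rank}

For a finite-dimensional graded space $V=\bigoplus_cV_c$, define
\[
\wdim V=\sum_c2^c\dim V_c .
\]
For homogeneous $u\in R$, let $\mu(u)=\wdim(uR)/\wdim R$. Weighted dimension is multiplicative under tensor products. Hence $\mu(u)$ can be computed using only the variables of $u$, and $\mu(uv)=\mu(u)\mu(v)$ if $u,v$ have disjoint variables. Single variables have $\mu(x)\ge1/2$ and $\mu(y)=1/3$.

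\begin{lemma}[Amplification]\label{lem:amp}
Let $v$ be homogeneous of nonnegative charge, with no constant term and with $\mu(v)\ge1/24$. Let $a\ge1$, and let $u$ be the sum of $n=1536a^2$ copies of $v$ on disjoint square-zero variables. Then $\mu(u^a)\ge1/8$.
\end{lemma}
\begin{proof}
Multiplication by $v$ is nilpotent and homogeneous. So the ring on the variables of $v$ has a Jordan basis made of chains $b,vb,\dots,v^{l-1}b$, with $b$ homogeneous and $v^lb=0$. Sample a basis element with probability proportional to $2^{\text{charge}}$. If it is $v^jb$ in a chain of length $l$, let $\xi=2j-(l-1)$.

The probabilities do not decrease along a chain. Thus $\Pr[\xi=i]\ge\Pr[\xi=-i]$ for $i>0$. Also,
\[
\mu(v)=\Pr[j\ge1]\le\Pr[\xi\ne0]+\Pr[\xi=0,\ j\ge1]\le\Pr[\xi\ne0]+\Pr[\xi=2],
\]
so $\Pr[\xi\neq0]\ge1/48$.

The ring on all $n$ copies is a direct sum indexed by $n$-tuples of chains. Each summand is a copy of $\F[z_1,\dots,z_n]/\langle z_1^{l_1},\dots,z_n^{l_n}\rangle$ on which $u$ acts as $\sum_iz_i$. By Theorem~\ref{thm:lef}, every product basis element with $\sum_i\xi_i\ge a$ lies in the image of $u^a$. Therefore
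\[
\mu(u^a)\ge\Pr[\xi_1+\dots+\xi_n\ge a]
\]
for independent copies $\xi_i$ of $\xi$.

The number $r$ of nonzero $\xi_i$ has mean at least $32a^2$ and variance at most its mean. By Chebyshev's inequality, $r\ge16a^2$ with probability at least $7/8$. Condition on values $|\xi_i|$ for which this holds. The signs are independent and each is positive with probability at least $1/2$, so making them uniform can only lower the probability of $\sum_i\xi_i\ge a$. For uniform signs, Theorem~\ref{thm:lo} gives $\Pr[|\sum_i\xi_i|<a]\le2a/\sqrt r\le1/2$, and symmetry gives $\Pr[\sum_i\xi_i\ge a]\ge1/4$. Hence $\mu(u^a)\ge7/32$.
\end{proof}

We have $\mu(v_0)\ge1/2$ and $\mu(v_{h+1})=\mu(u_h^{a_h})/3$. By induction, Lemma~\ref{lem:amp} gives
\begin{equation}\label{eq:mu}
\mu(Q^{a_H})\ge1/8.
\end{equation}

Call a homogeneous element of $R$ \emph{heavy} if its charge has absolute value at least $T$. Call an ideal \emph{negligible} if it is generated by at most $2^T/16$ heavy elements.

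\begin{lemma}\label{lem:rank}
Let $I$ be negligible, and let $S$ be the charge-zero subring of $R/I$. There is a real-valued function $\rk$ on matrices over $S$ such that:
\begin{enumerate}\itemsep0pt
\item $\rk(M+M')\le\rk M+\rk M'$ and $\rk(MM')\le\min(\rk M,\rk M')$;
\item $\rk M$ is at most the number of rows of $M$;
\item $\rk(Q^{a_H}M)\ge\rank(M)/16$ if $M$ has entries in $\F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z=\wdim R$. If $u$ is homogeneous of charge $c$, then multiplication by $u$ satisfies
\[
\wdim(uR)=2^c\wdim(R/\ker u).
\]
Both weighted dimensions are at most $Z$. So $\wdim(R/\ker u)\le2^{-T}Z$ if $c\ge T$, and $\wdim(uR)\le2^{-T}Z$ if $c\le-T$.

Let $K$ be the intersection of the kernels of the generators of positive charge. Let $J$ be the ideal generated by those of negative charge. Both are graded ideals, and $\wdim(R/K)+\wdim J\le Z/16$. The graded module $E=(K+J)/J$ is annihilated by $I$, and $\wdim E\le Z$. Since $Q$ preserves charge, \eqref{eq:mu} gives
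\[
\wdim(Q^{a_H}E)\ge\wdim(Q^{a_H}R)-\wdim(R/K)-\wdim J\ge Z/16 .
\]
An $m\times n$ matrix $M$ over $S$ acts as an $\F$-linear map $E_c^n\to E_c^m$ for each $c$. Define
\[
\rk M=\frac1Z\sum_c2^c\rank(M:E_c^n\to E_c^m).
\]
The first two properties follow from those of ordinary rank. If $M$ has entries in $\F$, then $\rk(Q^{a_H}M)=\rank(M)\cdot\wdim(Q^{a_H}E)/Z$, which gives the third.
\end{proof}

\subsection{Circuits modulo a negligible ideal}

\begin{lemma}\label{lem:kill}
Let $q\ge1$ be an integer. Suppose $u\in\m$ has degree at most $D$, and the charges of all its monomials have absolute value at least $1/q$. Then $u^{2Tq}\equiv0$ modulo at most $2(TqD+1)^{k+2}$ heavy elements of $R$. Modulo these elements, every power series in $u$ equals a truncation of degree at most $2TqD$ in $\w,\lambda$.
\end{lemma}
\begin{proof}
Split $u=u_++u_-$ by the sign of the charge. Take the homogeneous components of all coefficients, with respect to $\lambda$, of $u_+^{Tq}$ and $u_-^{Tq}$. They are heavy. Each power involves at most $(TqD+1)^k$ monomials in $\lambda$ and at most $(TqD+1)^2$ charges. Finally, every term of the binomial expansion of $(u_++u_-)^{2Tq}$ is divisible by $u_+^{Tq}$ or by $u_-^{Tq}$.
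\end{proof}

\begin{lemma}[Collapse]\label{lem:collapse}
Consider a circuit of size $s\le d^k$ and product-depth at most $\Gamma$, whose leaves are elements of $\F+\m$ of degree at most $2T$. There is a negligible ideal $I$ such that the charge-zero part of the output in $(R/I)[\lambda]$ has the form
\[
\sum_{j=1}^{2s+1}\exp(P_j)\,W_j .
\]
Here $P_j,W_j\in S[\lambda]$ have degree at most $\tau$, and each $P_j$ is nilpotent.
\end{lemma}
\begin{proof}
We process the gates from the leaves upwards and enlarge $I$ as we go. We maintain that each gate of product-depth $j<\Gamma$ is congruent to an element of $\F+\m$ of degree at most $D_{2j}$. This holds at the leaves and is preserved by sum gates.

Consider a product gate of product-depth $j+1\le\Gamma$ and fan-in $r$. Its inputs are congruent to $c_i+t_i$, where $c_i\in\F$ and $t_i\in\m$ has degree at most $D_{2j}$. Interpolate $\prod_i(z+c_i+t_i)$ at $r+1$ values $z\in\F$ for which all $z+c_i$ are nonzero. This expresses the gate as a linear combination of the $r+1$ elements
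\[
\exp(L_z),\qquad L_z=\sum_i\log\Bigl(1+\frac{t_i}{z+c_i}\Bigr).
\]
As $2j<H$, Lemma~\ref{lem:gap} lets us apply Lemma~\ref{lem:kill} to each $t_i$ with $q=q_{2j+1}$. Add the resulting heavy elements to $I$. We can now replace each $L_z$ by a congruent element of $\m$ of degree at most $D_{2j+1}$.

If $j+1<\Gamma$, then $2j+1<H$ as well. Apply the same two lemmas to each new $L_z$, with $q=q_{2j+2}$. The gate becomes congruent to an element of $\F+\m$ of degree at most $D_{2j+2}$, as required.

The output is a linear combination of leaves and product gates. The leaves together contribute one term, with $P_j=0$. The product gates contribute at most $2s$ scalar multiples of elements $\exp(L)$, where $L\in\m$ has degree at most $D_H$. For each of them write $L=P+L'$, where $P$ is the charge-zero part. All charges in $L'$ have absolute value at least $1/q_H$. One more use of Lemma~\ref{lem:kill} replaces $\exp(L')$ by an element $W'$ of degree at most $2Tq_HD_H=\tau$. The ideal $I$ is graded, so we may take charge-zero parts. That of $\exp(P)W'$ is $\exp(P)W$, where $W$ is the charge-zero part of $W'$.

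We used Lemma~\ref{lem:kill} at most $5s$ times. So $I$ has at most $10d^k(\tau+1)^{k+2}=2^{O(k\log T)}$ generators. This is at most $2^T/16$ when $C$ is large enough.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:lift}}

\begin{lemma}\label{lem:count}
Let $G$ have individual degree less than $d$. Suppose a circuit of size $s$ and product-depth at most $\Gamma$, with leaves in $\F+\m$ of degree at most $2T$, computes $\Phi=G(e^{\lambda_1Q},\dots,e^{\lambda_kQ})$ in $R[\lambda]$. Then $s\ge\|G\|/150$.
\end{lemma}
\begin{proof}
Since $\|G\|\le d^k$, we may assume $s\le d^k$. Take $I$ from Lemma~\ref{lem:collapse} and $\rk$ from Lemma~\ref{lem:rank}. As $\Phi$ has charge zero, it is a sum of $2s+1$ terms $\exp(P)W$ in $S[\lambda]$.

For a power series $\Psi$ in $\lambda$, let $M(\Psi)$ be the following matrix. Its rows are indexed by $\mathbf e\in\{0,\dots,d\ell-1\}^k$. Its columns are indexed by pairs $\mathbf i\in\{0,\dots,\ell-1\}^k$, $\mathbf j\in\{0,\dots,d-1\}^k$. The entry is the coefficient of $\lambda^{\mathbf e}$ in $\lambda^{\mathbf i}\,\partial_\lambda^{\mathbf j}\Psi$. The map $M$ is linear. We write $|\mathbf e|$ for the sum of the entries of $\mathbf e$.

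\emph{Upper bound.} We have $\partial^{\mathbf j}(\exp(P)W)=\exp(P)W_{\mathbf j}$ with $\deg W_{\mathbf j}\le(|\mathbf j|+1)\tau\le kd\tau$. So $\lambda^{\mathbf i}W_{\mathbf j}$ has individual degree less than $\ell+kd\tau=\ell(1+1/k)$. It follows that $M(\exp(P)W)$ is a product of two matrices over $S$ with inner dimension $\ell^k(1+1/k)^k\le3\ell^k$. Hence
\[
\rk M(\Phi)\le3(2s+1)\ell^k\le9s\ell^k.
\]

\emph{Lower bound.} Let $\varphi=G(e^{\lambda_1},\dots,e^{\lambda_k})\in\F[[\lambda]]$. The entries of $M(\Phi)$ and $M(\varphi)$ vanish unless $\mathbf e\ge\mathbf i$. In that case the first is $Q^{|\mathbf e|-|\mathbf i|+|\mathbf j|}$ times the second. Multiply row $\mathbf e$ of $M(\Phi)$ by $Q^{kd\ell-|\mathbf e|}$, and column $(\mathbf i,\mathbf j)$ by $Q^{kd+|\mathbf i|-|\mathbf j|}$. These exponents are nonnegative, and the result is $Q^{a_H}M(\varphi)$. Thus
\[
\rk M(\Phi)\ge\rank M(\varphi)/16.
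\]

By interpolation on the grid $\{0,\dots,d-1\}^k$, the derivatives $\partial^{\mathbf j}\varphi$ span the same space as the $\|G\|$ series $e^{\langle\mathbf c,\lambda\rangle}$, where $\mathbf c$ ranges over the exponent vectors of $G$. In one variable, the series $t^ie^{ct}$ with $0\le i<\ell$ and $0\le c<d$ form a basis of the solutions of $\prod_c(\partial_t-c)^\ell\psi=0$. A solution is determined by its first $d\ell$ coefficients, so these series stay independent modulo $t^{d\ell}$. Taking tensor products, the series $\lambda^{\mathbf i}e^{\langle\mathbf c,\lambda\rangle}$ stay independent on the rows of $M$. Therefore $\rank M(\varphi)=\|G\|\ell^k$.

Together, the two bounds give $\|G\|\le144s$.
\end{proof}

The substitution of Lemma~\ref{lem:gadget} turns a circuit for $G\circ A$ into a circuit for $\Phi$ whose leaves have degree at most $2$. Theorem~\ref{thm:lift} follows from Lemma~\ref{lem:count}.\qed

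\subsection{Allowing monomials at the leaves}

For odd depths we need a variant. Let $V=kN^{2\Gamma-1}$ be the number of variables of $A_1,\dots,A_k$. Obtain $A'$ from $A$ by replacing each variable with a sum of $N'=16V(B+1)$ new variables.

\begin{lemma}\label{lem:mono}
Let $G$ have individual degree less than $d$. A circuit of product-depth $\Gamma$ for $G\circ A'$ has size at least $\|G\|/150$, even if its leaves may be arbitrary monomials.
\end{lemma}
\begin{proof}
Assume that the size is at most $d^k$. Set each variable to zero independently with probability $1/2$. The probability that some leaf with more than $T$ distinct variables survives is at most $d^k2^{-T}\le1/4$. By Chebyshev's inequality, the probability that one of the $V$ new sums keeps fewer than $N'/4$ variables is at most $4V/N'\le1/4$. Fix an outcome in which neither event occurs.

Each sum still has at least $B+1$ variables. Assign to distinct survivors the terms provided by Lemma~\ref{lem:gadget}, and set the other survivors to zero. The circuit now computes $\Phi$. Every nonconstant term has degree at most $2$ and has square zero. So a monomial in at most $T$ distinct variables becomes an element of $\F+\m$ of degree at most $2T$. Apply Lemma~\ref{lem:count}.
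\end{proof}

\section{Applications of the lifting theorem}\label{sec:apps}

\subsection{Complexity of factors}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
For $d\ge4$ let $k=\lceil\log_2d\rceil$ and $G=\prod_{i=1}^k(1+z_i+\dots+z_i^{d-1})$, so that $\|G\|=d^k$. With a new variable $z_0$, put
\[
f_d=\prod_{i=1}^k(A_i^d-1)+z_0\prod_{i=1}^k(A_i-1)=(G\circ A+z_0)\prod_{i=1}^k(A_i-1).
\]
The middle expression expands into $2^{k+1}$ monomials in $z_0,A_1,\dots,A_k$. Merge the product in each monomial with the top gates of its gadgets. This gives a formula for $f_d$ of size $\poly(d)$, product-depth $\Gamma$ and depth $2\Gamma$.

The factor $g=G\circ A+z_0$ is monic and linear in $z_0$, hence irreducible. Setting $z_0=0$ and applying Theorem~\ref{thm:lift} shows that $g$ needs size $d^k/150$ at product-depth $\Gamma$. This proves the first part.

For the second part, use this family when $\Delta=2\Gamma$. When $\Delta=2\Gamma+1$, use $A'$ in place of $A$. In both cases $f_d$ has depth $\Delta$ and size $\poly(d)$. A circuit of size $s$ and depth $\Delta+1$ for $g$ gives an alternating formula of size $\poly(s)$. If its root is a product, then one child computes a scalar multiple of $g$, by irreducibility. So we may assume that the root is a sum.

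If $\Delta=2\Gamma$, this formula has product-depth at most $\Gamma$. If $\Delta=2\Gamma+1$, the product gates at distance $2\Gamma+1$ from the root compute monomials, and the formula above them has product-depth at most $\Gamma$. Theorem~\ref{thm:lift} or Lemma~\ref{lem:mono}, respectively, gives $\poly(s)\ge d^k/150$.
\end{proof}

\subsection{Complexity of power series roots}

Theorem~\ref{thm:lift} allows any $k$, so the bounds it gives can be exponential. This happens for the truncated roots of \cite[Theorem 4.1]{BKR25a}.

\begin{corollary}
For every $\Gamma\ge1$ there are polynomials $P_k(\x,y)$ of size $\poly(k)$ and product-depth $\Gamma$, with $P_k(\mathbf 0,0)=0$ and $\partial_yP_k(\mathbf 0,0)=1$, for which the following holds. The power series root through the origin, truncated at a suitable degree $\poly(k)$, requires size $\Omega(2^k)$ at product-depth $\Gamma$.
\end{corollary}
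\begin{proof}
Take $d=k+1$, $u=A_1+\dots+A_k$ and $P_k=y-yu-u$. The root is $u/(1-u)$. Every monomial of $u$ has degree $N^\Gamma$. So the truncation at degree $kN^\Gamma$ is $G\circ A$ for $G=\sum_{j=1}^k(z_1+\dots+z_k)^j$, and $\|G\|\ge2^k-1$.
\end{proof}

\section{Open questions}

\begin{enumerate}
\item \textbf{Even depths.} Is the optimal increase $2$ or $3$? By Theorem~\ref{thm:upper}, factors of sparse polynomials of polynomial degree have small depth-five circuits. By Theorem~\ref{thm:lower}, depth three is not enough. Is depth four enough?
\item \textbf{Positive characteristic.} Does Theorem~\ref{thm:lift} hold over $\overline{\F}_p$? Our proof uses characteristic zero for exponentials, logarithms and the Lefschetz property.
\end{enumerate}

\appendix
\section{The upper bound in positive characteristic}\label{app}

\begin{theorem}
Let $\F$ have characteristic $p$, and let $f=c\prod_if_i^{e_i}$ have degree $d\ge1$. Put $m=d(d+1)$. Suppose $\F$ is algebraically closed, or is finite with at least $16m^4$ elements. Let $g=\prod_if_i^{k_i}$, where each $k_i\le e_i$ is divisible by the largest power of $p$ that divides $e_i$. Then both conclusions of Theorem~\ref{thm:upper} hold for $g$.
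\end{theorem}

This covers $f_i^{p^l}$ when $e_i=p^le$ with $p\nmid e$, the case treated in \cite[Theorem 1.3]{BKR25a} and \cite[Theorem 5.1]{BKR25b}. Over finite fields we use a standard consequence of Weil's bound.

\begin{lemma}\label{lem:weil}
Let $M\in\F_q[y]$ have degree between $1$ and $m$, where $q\ge16m^4$. Every unit modulo $M$ is congruent to a product of $4m$ polynomials $y-\beta$ with $\beta\in\F_q$.
\end{lemma}
\begin{proof}
Let $U$ be the unit group, so $|U|<q^m$. Extend its characters by zero to the non-units. Weil's bound states that $|\sum_{\beta\in\F_q}\psi(y-\beta)|\le(m-1)\sqrt q$ for every nontrivial character $\psi$; see \cite{Wan97}. For the trivial character the sum is at least $q-m\ge q/2$. By orthogonality, $|U|$ times the number of representations of a given unit is greater than
\[
(q/2)^{4m}-q^m(m\sqrt q)^{4m}\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of the theorem]
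A good pair exists by Lemma~\ref{lem:good}. Follow the proof of Theorem~\ref{thm:product} with $\K=\F$, making two changes.

In Step 1, choose $j$ with $p^j>d$. Every element of $1+\langle\x\rangle\subset S$ has order dividing $p^j$. The hypothesis on $k_i$ gives an integer $c_i\ge0$ with $c_ie_i\equiv k_i\pmod{p^j}$. Take $W_i=y^{c_i}$.

In Step 2, if $\F$ is finite, use Lemma~\ref{lem:weil} with $M=\prod_i\pi_i^{d+1}$ to replace $W$ by a congruent product of linear polynomials.

We obtain \eqref{eq:product} with $r\le4m$ and all $\beta_j\in\F$. Its right side has degree at most $4md<|\F|$, so we can truncate it by interpolation over $\F$. This gives \eqref{eq:final} with all $\alpha_{ij}=0$. The size and depth are counted as in Section~\ref{sec:closure}; if the root of $f$ is a product, it merges with the new product layer.
\end{proof}

\end{document}
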